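\documentclass[11pt]{article}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\bS}{\mathbb S}
\newcommand{\E}{\mathbb E}
\newcommand{\cO}{\mathcal O}
\newcommand{\eps}{\varepsilon}
\newcommand{\tw}[1]{^{\langle #1\rangle}}
\DeclareMathOperator{\THH}{THH}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Tot}{Tot}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title{Topological Hochschild homology of complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Krause and Nikolaus identified the ring $\THH_*$ of a quotient of a discrete
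valuation ring with perfect residue field with the homology of an explicit
differential graded algebra. We prove such a formula for complete intersections
of arbitrary dimension and codimension, at every prime, allowing imperfect
residue fields. The algebra is built from the Jacobian matrix and from divided
powers twisted by an exponential of Artin--Hasse type. This solves the
differential and extension problems that Krause and Nikolaus left open for
regular local rings and their quotients. It also shows that the motivic
filtration on $\THH$ of these rings splits when there are finitely many
coordinates, and that the B\"okstedt class is a nonzerodivisor for complete
intersections in characteristic $p$.
\end{abstract}

\section{Introduction}

\subsection{Previous results}

Fix a prime $p$. B\"okstedt \cite{Bo} computed $\THH_*(\F_p)$ and $\THH_*(\Z)$.
Lindenstrauss and Madsen \cite{LM} treated number rings and their completions,
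and Brun \cite{Br} treated $\Z/p^k$. The main theorem of Krause and Nikolaus
\cite[Theorem 5.2]{KN} is the following. Let $V$ be a complete discrete
valuation ring with perfect residue field $\kappa$ of characteristic $p$. Let
$\pi$ be a uniformizer and $E$ its minimal polynomial over $W(\kappa)$, with
$E=p$ in equal characteristic. Then $\THH_*(V/\pi^k)$ is the homology ring of
\begin{equation}\label{eq:KN}
(V/\pi^k)[x]\langle y\rangle\otimes\Lambda(dz),\qquad
\partial x=E'(\pi)\,dz,\qquad \partial y^{[r]}=k\pi^{k-1}y^{[r-1]}\,dz .
\end{equation}
Their tool is a spectral sequence
\begin{equation}\label{eq:ss}
E^2=\THH_*(R/\bS[z_1,\dots,z_n];\Z_p)\otimes\Lambda(dz_1,\dots,dz_n)
\ \Longrightarrow\ \THH_*(R;\Z_p),
\end{equation}
which has only two rows when $n=1$. In \cite[\S9]{KN} they apply it to complete
regular local rings of dimension $n$ and obtain the answer for $n=2$. They leave
three problems open: extensions for $n\geq3$, longer differentials for $n\geq4$,
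and, for quotients by regular sequences, the ring structure of the $E^2$-term.

Later work describes the input of such spectral sequences. Building on
Bhatt--Morrow--Scholze \cite{BMS}, Liu--Wang \cite{LW} and
Antieau--Krause--Nikolaus \cite{AKN1,AKN2} express the relative groups through
Nygaard filtered prismatic envelopes, and carry out the descent for $V$ and
$V/\pi^k$. Liu and Wang also announce an extension of their descent method to
complete intersections. Bhatt and Lurie \cite[Remark 5.5.8]{BL} describe the
graded pieces of the motivic filtration on $\THH$ as fibres of Sen operators; see
\cite{IS} for recent work on the $p$-th piece. Mao \cite{Mao} realizes complete
regular local rings as Thom spectra. For ordinary Hochschild homology, a
Jacobian complex for complete intersections is classical \cite{Wo,GG}. To my
knowledge, the differentials and extensions for absolute $\THH$ of a general
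complete intersection, or even of a general ramified regular local ring, have
not been determined before.

\subsection{The theorem}

\begin{defn}
A \emph{framed ring} is a Noetherian, $p$-complete, $p$-torsion-free ring $P$
such that $P/p$ is a domain, together with a family $z=(z_i)_{i\in I}$ in $P$
for which the cotangent complex $L_{(P/p)/\F_p[z]}$ vanishes.
\end{defn}

Here are the main examples.
\begin{itemize}
\item The $p$-completion of an \'etale $\Z[z_1,\dots,z_n]$-algebra with
connected special fibre.
\item $C[[z_1,\dots,z_n]]$, where $C$ is a Cohen ring of a field $\kappa$ with
$[\kappa:\kappa^p]<\infty$.
\item The $p$-completion of $C[z_1,\dots,z_n]_{(p,z)}$, where $C$ is a Cohen
ring of any field $\kappa$ of characteristic $p$.
\end{itemize}
In the last two cases one adds lifts of a $p$-basis of $\kappa$ to the framing.

A framed ring has a unique Frobenius lift $\varphi$ with $\varphi(z_i)=z_i^p$;
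see (F4) below. Put $\delta(f)=(\varphi(f)-f^p)/p$. Let $\Omega^1$ be the
$p$-completion of $\Omega^1_{P/\Z}$. It is the $p$-completion of the free module
on the $dz_i$, and so it is flat. Let $\Omega$ be the exterior algebra on
$\Omega^1$, with $\Omega^1$ in homological degree $1$ and with zero
differential.

Fix $f_0,f_1,\dots,f_d\in P$ such that \emph{$\delta(f_0)$ is a unit}. Let
\[
R=P\otimes^{L}_{\Z[w_0,\dots,w_d]}\Z,\qquad
w_j\mapsto f_j\in P,\quad w_j\mapsto0\in\Z .
\]
For a regular sequence this is $P/(f_0,\dots,f_d)$. The condition on $f_0$ does
not restrict $R$: one can pass to the $p$-completion of $P[s]$ and add the
equation $f_0=s-p$, for which $\delta(f_0)\equiv-1$ modulo $p$. So the rings $R$
include:
\begin{itemize}
\item all complete local complete intersections whose residue field $\kappa$ has
characteristic $p$ and satisfies $[\kappa:\kappa^p]<\infty$;
\item all Artinian local complete intersections of residue characteristic $p$;
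\item Zariski locally, the $p$-completions of all local complete intersections
of finite type over $\Z$.
\end{itemize}

For $m\geq1$ we have $\varphi^m(f)=\varphi^{m-1}(f)^p+p\,\varphi^{m-1}(\delta f)$,
and hence $\varphi^m(f)-f^{p^m}\equiv p\,\varphi^{m-1}(\delta f)$ modulo $p^2$.
We may therefore define
\[
a_{j,m}=\frac{\varphi^m(f_j)-f_j^{p^m}}{\varphi^m(f_0)-f_0^{p^m}}\ \in P
\qquad(1\le j\le d,\ m\geq1).
\]
Put $F=P[1/p]$, and let $x,y_1,\dots,y_d$ be variables of degree $2$. Define
\emph{twisted divided powers} $y_j\tw r\in F[x,y_j]$, of degree $2r$, by
\begin{equation}\label{eq:gen}
\sum_{r\geq0}y_j\tw r\,t^r
=\exp\Bigl(y_jt+\sum_{m\geq1}a_{j,m}\frac{(xt)^{p^m}}{p^m}\Bigr).
\end{equation}
Since $y_j\tw r\equiv y_j^r/r!$ modulo $x$, the products
$x^{r_0}y_1\tw{r_1}\cdots y_d\tw{r_d}$ form an $F$-basis of $F[x,y_1,\dots,y_d]$.
Let $D$ be their $P$-span, and set
\[
K=D\otimes_P\Omega,\qquad
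\partial=df_0\,\frac{\partial}{\partial x}
+\sum_{j=1}^d df_j\,\frac{\partial}{\partial y_j}.
\]
Differentiating \eqref{eq:gen} shows that $D$ is stable under the partial
derivatives. Explicitly, $\partial$ is the $\Omega$-linear derivation with
\begin{equation}\label{eq:diff}
\partial x=df_0,\qquad
\partial y_j\tw r=y_j\tw{r-1}\,df_j
+\sum_{m\geq1}a_{j,m}\,x^{p^m-1}y_j\tw{r-p^m}\,df_0 ,
\end{equation}
where $y_j\tw r=0$ for $r<0$.

The map $\THH(\bS[z])\to\THH(R)$ makes $\THH(R;\Z_p)$ an algebra over
$R\otimes_P\Omega$; see Section~\ref{sec:chain}.

\begin{thm}\label{thm:main}
The module $D$ is a subring of $F[x,y_1,\dots,y_d]$, so $K$ is a commutative
differential graded algebra.
\begin{enumerate}
\item There is an equivalence of $R\otimes_P\Omega$-modules
\[
\THH(R;\Z_p)\simeq(R\otimes_PK)^\wedge_p
\]
which preserves the unit and the multiplication up to homotopy. In particular,
if $I$ is finite and $f_0,\dots,f_d$ is a regular sequence, then
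\[
\THH_*(R;\Z_p)\cong H_*(R\otimes_PK,\partial)
\quad\text{as graded $R$-algebras.}
\]
\item If $d=0$, or more generally if $f_1,\dots,f_d$ are monomials in the $z_i$,
the equivalence can be chosen to be one of $\E_1$-algebras over
$R\otimes_P\Omega$.
\end{enumerate}
\end{thm}

For $P=W(\kappa)[[z]]$, $f_0=E$ and $f_1=z^k$, all $a_{1,m}$ vanish and
$R\otimes_PK$ is \eqref{eq:KN}. So Theorem~\ref{thm:main} contains the theorem
of Krause and Nikolaus, and upgrades it to an $\E_1$-equivalence.

In Section~\ref{sec:app} we deduce the following for finite $I$.
\begin{itemize}
\item The spectral sequence \eqref{eq:ss} degenerates at $E^3$, with no additive
or multiplicative extensions, and the motivic filtration splits
(Corollary~\ref{cor:split}).
\item There is a closed formula for $\THH_*$ of complete regular local rings of
any dimension (Corollary~\ref{cor:reg}).
\item In characteristic $p$, there is an equivalence of modules
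$\THH(R)\simeq\HH(R/\F_p)\otimes_{\F_p}\THH(\F_p)$ (Corollary~\ref{cor:charp}).
No lift of the Frobenius of $R$ is assumed.
\end{itemize}

\begin{rem}
The twist in \eqref{eq:gen} cannot be omitted. Present $\F_p$ as
$\Z_p[[z]]/(z-p,\,p)$. With ordinary divided powers, $x^{p-1}dz$ would be a
nonzero class of odd degree. In $K$ it is a unit multiple of $\partial y_1\tw p$.

Base change along $\Omega\to P$ gives
$\THH_*(R/\bS[z];\Z_p)\cong R\otimes_PD$ for a regular sequence. The coefficient
of $t^p$ in \eqref{eq:gen} shows that
$y_j^p\equiv\bigl(\delta(f_j)/\delta(f_0)\bigr)x^p$ modulo $pD$. This is the
kind of multiplicative extension attributed to Liu and Wang in \cite[\S9]{KN},
and it is also visible in the prismatic descriptions \cite{LW,AKN1}. The new
content of Theorem~\ref{thm:main} is the computation of absolute $\THH$.
\end{rem}

As in \cite{KN}, the equivalence depends on the presentation of $R$. We make no
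claim about the circle action, or about coherent multiplicative structure beyond
part (2).

The proof has three steps. A chain rule gives
$\THH(P/\bS[w];\Z_p)\simeq U\otimes_\Lambda\Omega$, where
$U=\THH(\Z)\otimes_\Z P$ and $\Lambda$ is an exterior algebra with one generator
for each equation (Section~\ref{sec:chain}). Evaluation at perfectoid points
identifies $\pi_*(U\otimes_\Lambda P)$ with $D$ (Section~\ref{sec:lattice}).
Finally, the higher homotopy of $U$ lies in odd degrees, and this forces the
$\Lambda$-module $U$ and its product to be determined by $D$
(Section~\ref{sec:rigid}). The idea of working relative to $\bS[z]$ is from
\cite{BMS,KN}.

\section{Conventions and standard facts}

Tensor products are derived. Commutative differential graded algebras (cdgas)
are regarded as $\E_\infty$-algebras. A spectrum is \emph{even} if its odd
homotopy groups vanish. We use the base change formulas for $\THH$ freely. We
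also use that, over a connective ring spectrum $A$, the functor
$-\otimes_A\pi_0A$ detects equivalences of bounded below modules. The other
inputs are as follows.

\medskip\noindent\textbf{(F1)} (B\"okstedt \cite{Bo}.) For $i\geq1$ one has
$\THH_{2i-1}(\Z)=\Z/i$ and $\THH_{2i}(\Z)=0$. For a ring $B$ put
$U_B=\THH(\Z)\otimes_\Z B$. Then the fibre of $U_B\to B$ is $3$-connective. If
$B$ is torsion-free, this fibre has homotopy only in odd degrees.

\medskip\noindent\textbf{(F2)} A \emph{test ring} $\cO$ is either an
algebraically closed field of characteristic $p$, or the ring of integers of a
complete algebraically closed nonarchimedean extension of $\mathbb Q_p$. Let
$\cO^\flat$ be its tilt, $A=W(\cO^\flat)$, and $\theta\colon A\to\cO$ Fontaine's
map. The ring $A$ is local and $p$-torsion-free. The ideal $\ker\theta$ is
generated by a nonzerodivisor $\xi_0$, and $A$ is $(p,\xi_0)$-complete. Every
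element of $\cO$ has a compatible system of $p$-power roots, and so has the form
$\theta([b])$. The ring $\THH_*(\cO;\Z_p)$ is polynomial over $\cO$ on a class
of degree $2$ (B\"okstedt, Hesselholt; see \cite[Theorem 6.1]{BMS}).

\medskip\noindent\textbf{(F3)} For a flat $B$-module $M$, let $\Lambda_B(M)$ be
the exterior cdga on $M$ in degree $1$, with zero differential. Naturally in
$M$, it is the $\E_\infty$-algebra underlying the free animated (that is,
simplicial commutative) $B$-algebra on $M[1]$. Indeed, the shuffle product gives
a quasi-isomorphism of cdgas from $\Lambda_B(M)$ to the normalized bar
construction of $\mathrm{Sym}_B(M)$. For $M$ free, a map of animated
$B$-algebras out of $\Lambda_B(M)$ is determined up to homotopy by its effect on
$\pi_1$. By the Hochschild--Kostant--Rosenberg theorem,
$\HH(\Z[z]/\Z)\simeq\Lambda_{\Z[z]}(dz_i:i\in I)$ as animated algebras.

\medskip\noindent\textbf{(F4)} Let $P$ be framed. Let $B$ be a $\Z[z]$-algebra
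which is complete for a finitely generated ideal $J$ containing $p$. Then every
$\Z[z]$-algebra map $P\to B/J$ lifts uniquely to $B$. This is deformation
theory, since $L_{P/\Z[z]}$ vanishes modulo $p$.

\medskip\noindent\textbf{(F5)} (Dwork's lemma.) Let $A$ be a $p$-torsion-free
$\Z_{(p)}$-algebra with a Frobenius lift $\varphi$, and let $c\in A$. Then
\[
\exp\Bigl(\sum_{m\geq0}\varphi^m(c)\,t^{p^m}/p^m\Bigr)\in1+tA[[t]].
\]
Indeed, the $\varphi^m(c)$ are the ghost components of a Witt vector $(v_i)$ over
$A$, and the series is the product of the Artin--Hasse exponentials of the
$v_it^{p^i}$.

\section{A chain rule}\label{sec:chain}

In this section all algebras and tensor products are implicitly $p$-completed.

A \emph{chart} $(B,N)$ is a $p$-complete, $p$-torsion-free ring $B$ with a map
of commutative monoids $N\to(B,\cdot)$ such that $L_{(B/p)/\F_p[N]}=0$. A map of
charts is a compatible pair consisting of a ring map and a monoid map. A framed
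ring gives a chart in which $N$ is free on $I$.

For a map of $\E_\infty$-rings $Q\to B$ put
\[
T(Q)=B\otimes_Q\THH(Q)\simeq B\otimes_{B\otimes_\bS Q}B .
\]
By the second expression, $T(Q)$ corepresents the following functor on
$p$-complete $\E_\infty$-$B$-algebras $C$:
\[
G_Q(C)=\text{the loop space of }\Map_{\E_\infty}(Q,C)
\text{ at the point }Q\to B\to C .
\]
So $G_Q$ is a group object, and its unit corresponds to the augmentation
$T(Q)\to B$. A map $Q\to Q'$ over $B$ induces a homomorphism $G_{Q'}\to G_Q$.
Note that $T(B)=\THH(B)$ and $T(\Z)=U_B$.

\begin{lem}\label{lem:chart}
For a chart $(B,N)$, the map $U_B\otimes_BT(\bS[N])\to\THH(B)$ is an
equivalence.
\end{lem}

\begin{proof}
The source is $B\otimes_{\Z[N]}\THH(\Z[N])$. It suffices to check the claim
modulo $p$ and after base change along $\THH(\Z[N])\to\Z[N]$. The map then
becomes $B/p\to\HH((B/p)/\F_p[N])$. This is an equivalence by the
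Hochschild--Kostant--Rosenberg filtration, because the cotangent complex
vanishes.
\end{proof}

The augmentation of $T(\bS[N])$ therefore gives a retraction
$\rho\colon\THH(B)\to U_B$, natural in the chart. An element $g\in B$ gives an
$\E_\infty$-map $\bS[w]\to B$ with $w\mapsto g$. By (F3) we have
$T(\bS[w])\simeq\Lambda_B(e)$, where we choose the generator $e=-dw$. We obtain
maps of $\E_\infty$-$B$-algebras
\[
\alpha_g\colon\Lambda_B(e)\to\THH(B),\qquad
\eps_g=\rho\circ\alpha_g\colon\Lambda_B(e)\to U_B .
\]
The map $\alpha_g$ is natural for ring maps, and $\eps_g$ is natural for maps of
charts. If $g$ comes from $N$, then $\bS[w]\to B$ factors through $\bS[N]$. In
that case $\eps_g$ is \emph{trivial}, meaning that it factors through the
augmentation $\Lambda_B(e)\to B$.

Now let $P$ be framed, so that $T(\bS[z])\simeq\Omega$ by (F3). Let
$g_0,\dots,g_d\in P$ be arbitrary, and let $\bS[w]=\bS[w_0,\dots,w_d]$ map to
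$P$ by $w_j\mapsto g_j$. Put $\Lambda=T(\bS[w])=\Lambda_P(e_0,\dots,e_d)$. This
is the coproduct of the $\Lambda_P(e_j)$. So the maps above assemble to
$\alpha\colon\Lambda\to\THH(P)$ and $\eps\colon\Lambda\to U_P$.

\begin{prop}\label{prop:chain}
There is an equivalence of $\E_\infty$-$\Omega$-algebras
\[
\THH(P/\bS[w])\simeq U_P\otimes_\Lambda\Omega ,
\]
where $\Lambda\to U_P$ is $\eps$, and $\Lambda\to\Omega$ is the map of cdgas
$e_j\mapsto dg_j$. Its base change along $\Omega\to P$ is the equivalence
$\THH(P/\bS[z,w])\simeq U_P\otimes_\Lambda P$ induced by $\rho$.
\end{prop}

\begin{proof}
Write $G_z=G_{\bS[z]}$ and $G_w=G_{\bS[w]}$. By Lemma~\ref{lem:chart}, the
homomorphism $G_P\to G_\Z\times G_z$ is an equivalence. The inclusion of the
first factor corresponds to $\rho$. The inclusion of the second factor
corresponds to
\[
\THH(P)\to\THH(P)\otimes_{U_P}P=\HH(P/\Z)\simeq\Omega .
\]
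Let $\beta\colon\Lambda\to\Omega$ be the composite of $\alpha$ with this map.
It is induced by $\HH(\Z[w]/\Z)\to\HH(P/\Z)$, so it is a map of animated
$P$-algebras. By (F3) it is homotopic to the map of cdgas $dw_j\mapsto dg_j$.

The map $\alpha^*\colon G_\Z\times G_z\to G_w$ is a homomorphism, and
$(u,v)\simeq(u,1)\cdot(1,v)$. Hence there is a natural homotopy
\begin{equation}\label{eq:chain}
\alpha^*(u,v)\simeq\eps^*(u)\cdot\beta^*(v).
\end{equation}
The algebra $\THH(P/\bS[w])=\THH(P)\otimes_\Lambda P$ corepresents the fibre of
$\alpha^*$ over $1$. The fibre of the multiplication $G_w\times G_w\to G_w$ is
the graph of inversion. So by \eqref{eq:chain}, the fibre of $\alpha^*$ is
equivalent over $G_z$ to the pullback of
\[
G_\Z\xrightarrow{\ \eps^*\ }G_w
\xleftarrow{\ \mathrm{inv}\circ\beta^*\ }G_z .
\]
Over $v=1$ this is the tautological identification with the fibre of $\eps^*$.

Inversion on $G_w$ corresponds to exchanging the two factors of
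$\Lambda=P\otimes_{P[w]}P$. This is a map of animated algebras which acts by
$-1$ on $\pi_1$. By (F3), $\mathrm{inv}\circ\beta^*$ therefore corresponds to
$e_j=-dw_j\mapsto dg_j$. The Yoneda lemma finishes the proof.
\end{proof}

We need one rule for computing $\eps$.

\begin{lem}\label{lem:linear}
Let $(B,N)$ be a chart and $B\to B'$ a map of $p$-complete rings. Let
$a,b,c\in B$, where $a$ comes from $N$ and $c$ maps to zero in $B'$. After base
change to $B'$, the map $\eps_{a+bc}$ is homotopic to the composite
\[
\Lambda_{B'}(e)\xrightarrow{\ e\mapsto be\ }\Lambda_{B'}(e)
\xrightarrow{\ \eps_c\ }U_{B'} .
\]
\end{lem}

\begin{proof}
First let $a,b,c$ be variables. Consider the framed ring
$P_1=\Z[a,b,c]^\wedge_p$ and its quotient $P_2=P_1/c$. Let $N_2\subset P_2$
consist of $0$ and the monomials in $a,b$. Then
$\F_p[N_2]=\F_p[a,b]\times\F_p$. So $(P_2,N_2)$ is a chart, and $P_1\to P_2$ is
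a map of charts. It sends $a+bc$ to $a\in N_2$. Hence $\eps_{a+bc}$ becomes
trivial over $P_2$.

By \eqref{eq:chain}, over $P_2$ the map $\alpha_{a+bc}$ is then homotopic to
$\beta$ followed by the structure map $\Omega\to\THH(P_1)$. That structure map
is $(\alpha_a,\alpha_b,\alpha_c)$, and $d(a+bc)=da+b\,dc$ over $P_2$. Thus over
$P_2$ we have
\[
\alpha_{a+bc}\simeq(\alpha_a,\alpha_c)\circ(e\mapsto e_a+be_c),
\]
where $e_a$ and $e_c$ generate the sources of $\alpha_a$ and $\alpha_c$.

This formula involves only the maps $\alpha$, which are natural for all ring
maps. Apply the map $P_1\to B$ given by the elements $a,b,c$. The composite
$P_1\to B'$ factors through $P_2$, so the same formula holds for maps to
$\THH(B)\otimes_BB'$. Now compose with $\rho$ and use that $\eps_a$ is trivial.
\end{proof}

\section{The twisted divided power algebra}\label{sec:lattice}

From now on $g_j=f_j$, and we write $U=U_P$ and $\eps_j=\eps_{f_j}$. Both
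$\Lambda$ and $U$ are $p$-complete without completing, and \emph{we no longer
complete implicitly}.

A $\Lambda$-module $X$ \emph{has even cells} if it is the colimit of a sequence
$0=X_{-1}\to X_0\to X_1\to\cdots$ in which $X_m/X_{m-1}$ is a sum of copies of
$\Sigma^{2m}\Lambda$. The module $P$ has even cells, finitely many in each
dimension, with $X_0=\Lambda$. This is shown by the divided power resolution
\[
\Lambda\langle y_0,\dots,y_d\rangle\xrightarrow{\ \simeq\ }P,\qquad
\partial y_j^{[r]}=e_j\,y_j^{[r-1]} .
\]
For a $\Lambda$-module $X$ put
\[
h_*(X)=\pi_*(X\otimes_\Lambda P).
\]
An ordinary $P$-algebra $B$ is a $\Lambda$-algebra through the augmentation, and
the resolution gives $h_*(B)=B\langle y_0,\dots,y_d\rangle$. This identification
is compatible with $B$-linear changes of the basis $e_j$, with the $y_j$
transforming in the same way. We write $x=y_0$, so that
$h_*(F)=F[x,y_1,\dots,y_d]$.

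\begin{prop}\label{prop:lattice}
The map of $\Lambda$-algebras $U\to P\to F$ induces an injection
$h_*(U)\to h_*(F)$ with image $D$. In particular, $D$ is a ring.
\end{prop}

We first describe $\eps$ at a point with values in a test ring.

\begin{lem}\label{lem:point}
Let $\iota\colon P\to\cO$ be a ring map to a test ring, and let
$A=W(\cO^\flat)$. There are $c_1,\dots,c_d\in A$ with the following properties,
where $\gamma_j=\theta(c_j)$.
\begin{enumerate}
\item[(a)] Over $\cO$, the map $\eps_j$ is homotopic to
$\eps_0\circ(e_j\mapsto\gamma_je_0)$.
\item[(b)] There is an equivalence of $\cO$-algebras
$U_\cO\otimes_{\Lambda_\cO(e_0)}\cO\simeq\THH(\cO;\Z_p)$.
\item[(c)] If $\cO$ has characteristic zero, then
$\iota(a_{j,m})=\theta(\varphi^m(c_j))$ for all $m\geq1$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose $z_i^\flat\in\cO^\flat$ with $\theta([z_i^\flat])=\iota(z_i)$. By (F4)
there is a map $\tilde\iota\colon P\to A$ with $z_i\mapsto[z_i^\flat]$ which
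lifts $P\to\cO/p$. The uniqueness in (F4) gives $\theta\tilde\iota=\iota$ and
$\tilde\iota\varphi=\varphi\tilde\iota$: in each case the two maps agree on the
$z_i$ and agree modulo $p$.

The Teichm\"uller map makes $(A,\cO^\flat)$ a chart, since $A/p$ and the monoid
algebra $\F_p[\cO^\flat]$ are both perfect. The map $\tilde\iota$ is a map of
charts. The trivial monoid also gives a chart on $A$, so $U_A\to\THH(A;\Z_p)$ is
an equivalence by Lemma~\ref{lem:chart}. Hence its retraction $\rho$ is an
equivalence too.

Choose $b_j\in\cO^\flat$ with $\theta([b_j])=\iota(f_j)$ for $0\le j\le d$. Put
$\xi=\tilde\iota(f_0)-[b_0]$, which lies in $\ker\theta$. Since
$\delta([b_0])=0$, the addition formula for $\delta$ gives
$\delta(\xi)\equiv\tilde\iota(\delta f_0)$ modulo $\xi$. So $\delta(\xi)$ is a
unit. Write $\xi=u\xi_0$. Then
$\delta(\xi)=\varphi(u)\delta(\xi_0)+\xi_0^p\delta(u)$, so $u$ is a unit. Thus
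$\xi$ generates $\ker\theta$, and we can write
\begin{equation}\label{eq:teich}
\tilde\iota(f_j)=[b_j]+c_j\xi\qquad(0\le j\le d),\qquad c_0=1 .
\end{equation}

(a) By Lemma~\ref{lem:linear}, over $\cO$ we have
$\eps_j\simeq\eps_\xi\circ(e_j\mapsto\gamma_je)$ for all $j$. For $j=0$ this
says $\eps_0\simeq\eps_\xi$.

(b) Let $\bS[w]\to A$ send $w$ to $\xi$, so that $A\otimes_{\bS[w]}\bS=\cO$.
Since $\rho$ is an equivalence and $\eps_0\simeq\eps_\xi$ over $\cO$, we have
$p$-adic equivalences
\[
U_\cO\otimes_{\Lambda_\cO(e_0)}\cO\simeq\THH(A/\bS[w])\otimes_A\cO
\simeq\THH(\cO).
\]
The left side is a connective $\cO$-module with finitely many cells in each
dimension, so it is already $p$-complete.

(c) Applying $\theta\varphi^m$ to \eqref{eq:teich} gives
\[
\iota\bigl(\varphi^m(f_j)-f_j^{p^m}\bigr)
=\theta\varphi^m(c_j)\cdot\theta\varphi^m(\xi).
\]
For $j=0$ the left side is $p$ times a unit. Divide by this case.
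\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lattice}]
\emph{Step 1: one equation.} Put $T_0=U\otimes_{\Lambda_P(e_0)}P$. Its homotopy
groups are finitely generated over $P$. By (F1), the map
$T_0\to P\otimes_{\Lambda_P(e_0)}P$ is an isomorphism on $\pi_2$, also after any
base change. Let $x\in\pi_2T_0$ be the class which maps to $y_0$. Its powers
give a map
\[
\bigoplus_{i\geq0}\Sigma^{2i}P\to T_0 .
\]
Every maximal ideal of $P$ contains $p$. By Lemma~\ref{lem:point}(b) and (F2),
the map becomes an equivalence over the algebraic closure of the residue field
of each maximal ideal. Apply Nakayama's lemma to the lowest homotopy group of
the cofibre. This shows that the map is an equivalence, so $\pi_*T_0=P[x]$.

\emph{Step 2: freeness.} We have
$U\otimes_\Lambda P=T_0\otimes_{\Lambda_P(e_1,\dots,e_d)}P$. The cells of $P$
give a filtration of this module whose $m$-th quotient is a finite sum of copies
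of $\Sigma^{2m}T_0$. Everything is even, so all boundary maps vanish. Hence
$h_*(U)$ is even and finite free over $P$ in each degree. In particular
$h_*(U_B)=h_*(U)\otimes_PB$ for every $P$-algebra $B$. Since $U[1/p]=F$ by (F1),
the map $h_*(U)\to h_*(F)$ is injective, and it becomes an isomorphism after
inverting $p$.

\emph{Step 3: reduction to one point.} The ring $P$ is a domain, because it is
$p$-adically separated and $p$ is a prime nonzerodivisor. The localization
$P_{(p)}$ is a discrete valuation ring with uniformizer $p$. Embed it in a test
ring $\cO$ of characteristic zero. Then $F\cap\cO=P$ inside $\cO[1/p]$.

In each degree, $h_*(U)$ and $D$ are the $P$-spans of two $F$-bases of $h_*(F)$.
If their $\cO$-spans agree, then the change of basis matrix and its inverse have
entries in $F\cap\cO=P$. So it suffices to compare the $\cO$-spans inside
$\cO[1/p][x,y_1,\dots,y_d]$. Take $c_j$ and $\gamma_j$ from
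Lemma~\ref{lem:point}. We show that both spans are equal to
\begin{equation}\label{eq:pd}
\cO[x]\langle y_1-\gamma_1x,\ \dots,\ y_d-\gamma_dx\rangle ,
\end{equation}
with ordinary divided powers.

\emph{Step 4: the span of $h_*(U)$.} Put $e_j'=e_j-\gamma_je_0$ for $j\geq1$.
The algebra $\Lambda_\cO$ is the coproduct of the $\Lambda_\cO(e_j)$. So
Lemma~\ref{lem:point}(a) shows that $\eps$ is homotopic over $\cO$ to
\[
\Lambda_\cO=\Lambda_\cO(e_0)\otimes_\cO\Lambda_\cO(e_1',\dots,e_d')
\xrightarrow{\ e_j'\mapsto0\ }\Lambda_\cO(e_0)\xrightarrow{\ \eps_0\ }U_\cO .
\]
Therefore
\[
U_\cO\otimes_{\Lambda_\cO}\cO\simeq(T_0\otimes_P\cO)\otimes_\cO
\bigl(\cO\otimes_{\Lambda_\cO(e'_1,\dots,e'_d)}\cO\bigr).
\]
This is compatible with the map induced by $U_\cO\to\cO$, because algebra maps
from a connective algebra to a discrete one are determined by $\pi_0$. The first
factor contributes $\cO[x]$. The second contributes the divided power algebra on
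the classes $y_j-\gamma_jx$, which correspond to the $e_j'$. This gives
\eqref{eq:pd}.

\emph{Step 5: the span of $D$.} By Lemma~\ref{lem:point}(c), over $\cO[1/p]$ the
series \eqref{eq:gen} equals
\[
\exp\bigl((y_j-\gamma_jx)t\bigr)\cdot H_j(xt),\qquad
H_j(t)=\exp\Bigl(\sum_{m\geq0}\theta\varphi^m(c_j)\,t^{p^m}/p^m\Bigr).
\]
By (F5), $H_j$ lies in $1+t\cO[[t]]$, and hence so does $H_j^{-1}$. So the
$y_j\tw r$ and the $(y_j-\gamma_jx)^r/r!$ span the same $\cO[x]$-module. Taking
products over $j$ gives \eqref{eq:pd} again.
\end{proof}

\section{Rigidity and the proof of the theorem}\label{sec:rigid}

\begin{lem}\label{lem:rigid}
Let $X$ be a $\Lambda$-module with even cells, and let $Y$ be an even
$\Lambda$-module.
\begin{enumerate}
\item[(a)] Every map $X\to\Sigma^{-1}Y$ is null.
\item[(b)] A map $g\colon X\to Y$ with $h_*(g)=0$ is null.
\end{enumerate}
\end{lem}

\begin{proof}
In both cases we factor the map successively through $X/X_0$, $X/X_1$, and so
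on. It then factors through the colimit of these, which is zero. Suppose that it
has been factored through a map $g'$ with source $X/X_{m-1}$. We must show that
$g'$ is null on $X_m/X_{m-1}$. This restriction is given by a family of elements
in $\pi_{2m}$ of the target. In case (a) that group is zero.

For (b), note first that $\pi_*Y\to h_*(Y)$ is injective. Indeed, the cofibre of
$Y\to Y\otimes_\Lambda P$ is filtered by sums of even suspensions of $Y$, so it
is even. Next, $h_*(X)\to h_*(X/X_{m-1})$ is surjective, because
$h_*(X_{m-1})$ and $h_*(X/X_{m-1})$ are both even. Hence $h_*(g')=0$. So the
elements in question vanish in $h_{2m}(Y)$, and therefore in $\pi_{2m}Y$.
\end{proof}

By Proposition~\ref{prop:lattice}, we can form the cdga over $\Lambda$
\[
\widetilde K=D\otimes_P\Lambda,\qquad
\partial=e_0\frac{\partial}{\partial x}
+\sum_{j=1}^de_j\frac{\partial}{\partial y_j}.
\]
Filtering by the degree in $D$ shows that $\widetilde K$ has even cells. It also
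shows that tensor products with $\widetilde K$ over $\Lambda$ need not be
derived. Thus $h_*(\widetilde K)=D$ and $\widetilde K\otimes_\Lambda\Omega=K$.

\begin{prop}\label{prop:model}
There is an equivalence of $\Lambda$-modules $\lambda\colon\widetilde K\to U$
which preserves the unit and the multiplication up to homotopy.
\end{prop}

\begin{proof}
Let $q\colon U\to F$ be the map of Proposition~\ref{prop:lattice}, and let $Y$
be its cofibre. The map $\pi_0U=P\to F$ is injective, and the remaining homotopy
of $U$ is odd by (F1). So $Y$ is even.

Let $q'\colon\widetilde K\to P\to F$ be the augmentation. The localization
$\widetilde K[1/p]$ is exactly the divided power resolution of $F$. Hence
$h_*(q')$ is the inclusion $D\subset h_*(F)$. By Proposition~\ref{prop:lattice},
$h_*(q)$ and $h_*(q')$ have the same image. So the composite
$\widetilde K\to F\to Y$ is zero on $h_*$, and it is null by
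Lemma~\ref{lem:rigid}(b).

We therefore get a map $\lambda\colon\widetilde K\to U$ with
$q\lambda\simeq q'$. Both $h_*(q)$ and $h_*(q')$ are injective with image $D$,
so $h_*(\lambda)$ is an isomorphism. Both modules are connective, so $\lambda$
is an equivalence.

The fibre of $q$ is $\Sigma^{-1}Y$. By Lemma~\ref{lem:rigid}(a), two maps from a
module with even cells to $U$ are homotopic as soon as their composites with $q$
are. The modules $\Lambda$ and $\widetilde K\otimes_\Lambda\widetilde K$ have
even cells, and $q$ and $q'$ are maps of $\Lambda$-algebras. Hence $\lambda$
preserves the unit, and
$\lambda\circ\mathrm{mult}\simeq\mathrm{mult}\circ(\lambda\otimes\lambda)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
That $D$ is a ring is part of Proposition~\ref{prop:lattice}.

(1) Since $R=P\otimes_{\bS[w]}\bS$, base change gives
$\THH(R)\simeq R\otimes_P\THH(P/\bS[w])$. After $p$-completion,
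Propositions~\ref{prop:chain} and~\ref{prop:model} give
\begin{equation}\label{eq:final}
\THH(R)\simeq R\otimes_P(U\otimes_\Lambda\Omega)
\simeq R\otimes_P(\widetilde K\otimes_\Lambda\Omega)=R\otimes_PK .
\end{equation}
The first equivalence is one of $\E_\infty$-algebras over $R\otimes_P\Omega$.
The second is obtained from $\lambda$ by a symmetric monoidal functor, so it
preserves the unit and the multiplication up to homotopy. If $I$ is finite, the
homology groups of $R\otimes_PK$ are finitely generated over $P$, so this
complex is already $p$-complete.

(2) By \eqref{eq:final}, it suffices to show that $\widetilde K\simeq U$ as
$\E_1$-$\Lambda$-algebras. Put $\Lambda_0=\Lambda_P(e_0)$. Since $f_1,\dots,f_d$
are monomials, $\eps_1,\dots,\eps_d$ are trivial. So the $\Lambda$-algebra $U$
is restricted along the map $\Lambda\to\Lambda_0$ which kills $e_1,\dots,e_d$.

Also all $a_{j,m}$ vanish, so $D=P[x]\langle y_1,\dots,y_d\rangle$. Let
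$K_0=\Lambda_0[x]$ with $\partial x=e_0$. Killing $e_j$ and $y_j^{[r]}$ for
$j,r\geq1$ gives a quasi-isomorphism $\widetilde K\to K_0$ of cdgas over
$\Lambda$. It remains to compare $K_0$ and $U$ over $\Lambda_0$.

Let $\mathcal E$ be the $\E_1$-$\Lambda_0$-algebra obtained from $\Lambda_0$ by
attaching one $2$-cell along $e_0$. The class $e_0$ vanishes in $K_0$, and it
vanishes in $U$ because $\pi_1U=0$. So there are $\E_1$-$\Lambda_0$-algebra maps
$K_0\leftarrow\mathcal E\to U$.

The algebra $\mathcal E\otimes_{\Lambda_0}P$ is the free $\E_1$-$P$-algebra on a
class of degree $2$. This class maps to $\pm y_0$ in
$\pi_2(P\otimes_{\Lambda_0}P)$, because the cofibre of
$e_0\colon\Sigma\Lambda_0\to\Lambda_0$ is the $2$-skeleton of $P$. Both
$K_0\otimes_{\Lambda_0}P$ and $U\otimes_{\Lambda_0}P=T_0$ have homotopy ring
$P[x]$ with $x\mapsto y_0$; for $T_0$ this is Step~1 in
Section~\ref{sec:lattice}. So both maps become equivalences after applying
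$-\otimes_{\Lambda_0}P$, and hence they are equivalences.
\end{proof}

\section{Consequences}\label{sec:app}

In this section $I=\{1,\dots,n\}$ is finite, and $K_R=R\otimes_PK$.

\subsection{Degeneration and splitting}

Give $x$ and the $dz_i$ weight $1$, and give $y_j\tw r$ weight $r$. The product
and the differential respect weights. So $K_R=\bigoplus_{i\geq0}K_R(i)$, where
$K_R(i)$ is a finite complex of finite free $R$-modules.

\begin{cor}\label{cor:split}
Let $f_0,\dots,f_d$ be a regular sequence.
\begin{enumerate}
\item The spectral sequence \eqref{eq:ss} degenerates at $E^3$, and
$E^\infty\cong\THH_*(R;\Z_p)$ as graded $R$-algebras.
\item The motivic filtration of \cite{BMS} on $\THH(R;\Z_p)$ splits. Its $i$-th
step is $\bigoplus_{l\geq i}K_R(l)$, and its $i$-th graded piece is $K_R(i)$.
\end{enumerate}
\end{cor}

\begin{proof}
(1) By its construction in \cite[\S7]{KN}, the spectral sequence comes from the
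filtration $\THH(R;\Z_p)\otimes_\Omega\tau_{\geq j}\Omega$. The equivalence of
Theorem~\ref{thm:main} is $\Omega$-linear and multiplicative over $\Omega$. It
identifies this filtration with the filtration of $K_R$ by form degree. That
filtration comes from a multiplicative grading which $\partial$ raises by
exactly one. Both claims follow.

(2) We use the following result of Hahn, Raksit and Wilson \cite{HRW}. For a
quasisyntomic ring, such as $R$, the motivic filtration on
$\mathcal T=\THH(R;\Z_p)$ is the $p$-complete even filtration. Its $i$-th step
is $\Tot\tau_{\geq2i}(\mathcal B^{\otimes_{\mathcal T}\bullet+1})$, with
completed tensor products, for any $p$-completely evenly faithfully flat map
$\mathcal T\to\mathcal B$ with $\mathcal B$ even, $p$-complete and of bounded
$p$-power torsion.

Take $\mathcal B=\mathcal T\otimes_\Omega P$, whose homotopy ring is
$R\otimes_PD$. The flatness condition holds because $P$ has even cells over
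$\Omega$: for every even $\mathcal T$-algebra $C$, the $C$-module
$C\otimes_\Omega P$ is free on even generators, one of which is $1$.

By Theorem~\ref{thm:main}, the cosimplicial object is
$K_R\otimes_\Omega P^{\otimes_\Omega\bullet+1}$, which is graded by weight. Its
$m$-th term is $(R\otimes_PD)\otimes_P(P\otimes_\Omega P)^{\otimes_Pm}$. The
weight $l$ part of this term has homotopy only in degree $2l$. So
$\tau_{\geq2i}$ is the product of the parts of weight at least $i$. The fibre of
$\Omega\to P$ has positive weight, so the weight $l$ part totalizes to $K_R(l)$.
Finally, $K_R(l)$ is $l$-connective, so the product over $l\geq i$ equals the
sum.
\end{proof}

\subsection{Regular local rings}

Let $R$ be a complete regular local ring of mixed characteristic $(0,p)$, with
residue field $\kappa$ and $[\kappa:\kappa^p]<\infty$. By the Cohen structure
theorem, $R=P/f$, where $P$ is a power series ring over a Cohen ring and $f$ has
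constant term $p$. Then $\delta(f)$ has constant term $\delta(p)$, so it is a
unit. Let $M^j=R\otimes_P\bigwedge^j\Omega^1$, which is free of rank
$\binom nj$. Let
\[
Z^j=\ker(df\wedge-\colon M^j\to M^{j+1}),\qquad B^j=df\wedge M^{j-1}
\]
be the cocycles and coboundaries of the Koszul complex of the partial
derivatives of $f$.

\begin{cor}\label{cor:reg}
As an $\E_1$-$R$-algebra, $\THH(R;\Z_p)$ is the cdga
$R[x]\otimes\Lambda(dz_1,\dots,dz_n)$ with $\partial x=df$. Consequently
\[
\THH_q(R;\Z_p)\cong M^q/B^q\ \oplus\
\bigoplus_{i\geq1}\bigl(Z^{q-2i}/(i+1)B^{q-2i}\bigr)\cdot x^i ,
\]
with product $(\omega x^i)(\eta x^l)=(\omega\wedge\eta)x^{i+l}$.
\end{cor}

\begin{proof}
Apply Theorem~\ref{thm:main}(2) with $d=0$. We have
$\partial(x^i\omega)=ix^{i-1}df\wedge\omega$, and $R$ is torsion-free.
\end{proof}

For $n=1$ and $\kappa$ perfect this gives $\THH_{2i-1}(R;\Z_p)=R/(if')$, the
formula of Lindenstrauss and Madsen \cite{LM}.

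\subsection{Characteristic $p$}

Write $\THH_*(\F_p)=\F_p[\mu]$. For an $\F_p$-algebra $S$, the cofibre of $\mu$
on $\THH(S)$ is $\HH(S/\F_p)$.

\begin{cor}\label{cor:charp}
\begin{enumerate}
\item If $f_0=p$, there is an equivalence of
$R\otimes_{\F_p}\THH(\F_p)$-modules
\[
\THH(R)\simeq\HH(R/\F_p)\otimes_{\F_p}\THH(\F_p).
\]
\item Let $S$ be Zariski locally a quotient of a regular Noetherian
$\F_p$-algebra by a regular sequence. Then for all $q$ there is an exact
sequence
\[
0\to\THH_{q-2}(S)\xrightarrow{\ \mu\ }\THH_q(S)\to\HH_q(S/\F_p)\to0 .
\]
\end{enumerate}
\end{cor}

\begin{proof}
(1) Let $D'\subset D$ be the span of the products $\prod_jy_j\tw{r_j}$, so that
$D=\bigoplus_ix^iD'$. Since $df_0=0$, formula \eqref{eq:diff} shows that
$M=R\otimes_PD'\otimes_P\Omega$ is a subcomplex of $K_R$. Theorem~\ref{thm:main}
gives an $R\otimes_P\Omega$-linear map $M\to\THH(R)$. Extend it to
\[
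\psi\colon M\otimes_{\F_p}\THH(\F_p)\to\THH(R).
\]

By the last sentence of Proposition~\ref{prop:chain}, the identification
$\THH(R/\bS[z])\simeq R\otimes_P(U\otimes_\Lambda P)$ is induced by $\rho$. So
it is compatible with the same identification for the framed ring $\Z_p$ and the
single equation $f_0=p$. In that case $x$ generates $\THH_2(\F_p)$. Hence $\mu$
maps to a unit multiple of $x$ in $\pi_2(R\otimes_PD)$.

It follows that $\psi\otimes_\Omega P$ is an equivalence, and hence so is
$\psi$. Taking the cofibre of $\mu$ shows that $M\simeq\HH(R/\F_p)$.

(2) We must show that $\mu$ acts injectively on $\THH_*(S)$. This property is
Zariski local, and it is preserved by filtered colimits. By Popescu's theorem
\cite[Tag 07GC]{St}, a regular Noetherian $\F_p$-algebra is a filtered colimit
of smooth ones. So it suffices to treat the derived quotient of a smooth
$\F_p$-algebra by finitely many elements. Locally, a smooth $\F_p$-algebra is a
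domain which is \'etale over a polynomial ring, so it has the form $P/p$ with
$P$ framed. Now apply (1), which does not require the sequence to be regular.
\end{proof}

\begin{rem}
Part (2) fails for general $\F_p$-algebras. Let $p$ be odd, let
$g=z_1z_2+z_3z_4+z_5z_6$, and let $S=\Z[z]/J$ with
$J=(p,z_1^p,\dots,z_6^p,g)$. This is Koblitz's example; see \cite[\S3]{BO}.

Reversal of the circle acts on $\THH_2(S)=\HH_2(S/\Z)$. Its $(-1)$-eigenspace is
$H_1(L_{S/\Z})\subset J/J^2$, and $\mu$ is the class of $p$ up to a unit. Since
$p\,\delta(g)=\varphi(g)-g^p$ lies in $J^2$, we get $\delta(g)\mu=0$.

On the other hand, $\delta(g)\neq0$ in $S$. To see this, grade $S$ by $\Z^3$,
giving $z_{2i-1}$ and $z_{2i}$ the $i$-th basis vector and its negative. The
degree zero part is $\F_p[a,b]/(a^p,b^p)$, where $a=z_1z_2$ and $b=z_3z_4$. In
this ring $\delta(g)$ is the nonzero element $(a^p+b^p-(a+b)^p)/p$.
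\end{rem}

\end{document}
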